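\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newcommand{\q}{\mathfrak q}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\bb}{\mathfrak b}
\newcommand{\nn}{\mathfrak n}
\newcommand{\mm}{\mathfrak m}
\newcommand{\uu}{\mathfrak u}
\newcommand{\XX}{\mathfrak X}
\newcommand{\oC}{\mathbb C}
\newcommand{\oZ}{\mathbb Z}
\newcommand{\daha}{\mathbb H}
\newcommand{\ee}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\newcommand{\RR}{\mathsf R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\repZ}{\mathscr Z}
\newcommand{\repT}{\mathscr T}
\newcommand{\modS}{\mathscr S}
\newcommand{\ribbon}{\boldsymbol v}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\pr}{pr}
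\DeclareMathOperator{\Hilb}{Hilb}
\numberwithin{equation}{section}
\swapnumbers
\newtheorem{Thm}[subsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}

\begin{document}

\title[DAHA and small quantum groups]{Double affine Hecke algebra and the
center of the small quantum group in arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every simple Lie algebra we construct a representation of the double
affine Hecke algebra at an odd root of unity whose symmetrization is the
$G$-invariant center of the small quantum group, with its multiplication and
modular group action. For $s\ell(n)$ we obtain the whole center. This proves
the conjecture of Bezrukavnikov, Boixeda Alvarez, Shan and Vasserot on the
invariant center and that of Lachowska and Qi on diagonal coinvariants.
\end{abstract}

\maketitle

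\section{Introduction}
Mutafyan and Tipunin~\cite{MT} found a representation of the rank one double
affine Hecke algebra (DAHA) whose symmetrization is the center of the
restricted quantum $s\ell(2)$, as an algebra and as a representation of the
modular group~\cite{FGST}. Their proof compares explicit bases. In higher
rank even the dimension of the center has been conjectural.

Let $Z$ be the center of the small quantum group $\uu$ of a simple Lie
algebra~$\g$. The adjoint group $G$ acts on $Z$ through the quantum Frobenius
map. Lachowska and Qi conjectured that for $s\ell(n)$ this action is
trivial~\cite{LQ3} and the principal block of $Z$ is the bigraded space of
diagonal coinvariants~\cite{LQ1}. Bezrukavnikov, Boixeda Alvarez, Shan and
Vasserot~\cite{BBASV} embedded the invariant cohomology of an affine Springer
fiber in $Z^G$, computed its dimension (see also \cite{BAL,HKL}), and
conjectured that the embedding is onto. The matching upper bound was known in
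types $A_1,\dots,A_4$, $B_2$, $G_2$ and for certain singular blocks;
see~\cite{HKL}. We extend the theorem of~\cite{MT} to all $\g$, at roots of
unity of odd order, and prove these conjectures on the way.

\subsection{DAHA}
Let $\g$ have rank $r$, Cartan subalgebra $\h$, Weyl group $W$, weight and
root lattices $P\supset Q$, Coxeter number $h$ and exponents $e_1,\dots,e_r$.
We identify $\h$ with $\h^*$ so that short roots have square length~$2$. Fix
an odd integer $\ell>h$, prime to $[P:Q]$ and to the bad primes of $\g$, and a
primitive $\ell$th root of unity $\q$. Fractional powers $\q^{(\lambda,\mu)}$
are taken to be $\ell$th roots of unity.

Let $\daha$ be Cherednik's algebra~\cite{Ch}, with generators $X_\mu$, $Y_\mu$
($\mu\in P$) and $T_1,\dots,T_r$, at the parameters
\[
 q=\q^2,\qquad t_\alpha=q_\alpha=\q^{(\alpha,\alpha)}.
\]
In rank one this is the choice $t=\q^2$ of~\cite{MT}. Since $\ell>h$, the
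Poincar\'e polynomial of the finite Hecke algebra does not vanish, so its
symmetrizer $\ee$ is defined. The braid group $B_3$, the projective
$PSL(2,\oZ)$ of~\cite{Ch}, acts on $\daha$ and fixes the $T_i$. It is generated
by the Fourier automorphism $\sigma$ and the conjugation $\tau_+$ by the
Gaussian. For a Weyl module $V$ with character $\chi_V$ we put
\[
 C_V=\chi_V(X),\qquad H_V=\chi_V(Y^{-1}).
\]
Then $\sigma(C_V)=H_V$ and $\sigma(H_V)=C_{V^*}$.

\subsection{The representation}
Let $(x,y)$ be a point of $\h^2=\h\oplus\h$. For a root $\alpha$, let
$I_\alpha\subset\oC[\h^2]$ be the ideal generated by $(\alpha,x)$ and
$(\alpha,y)$. Put
\begin{gather*}
 \mathsf{Der}=\{\phi\in\h\otimes\oC[\h^2]:\ (\alpha,\phi)\in I_\alpha
 \text{ for all }\alpha\},\\
 I=\{(x,\phi)+(y,\psi):\ \phi,\psi\in\mathsf{Der}\},\qquad
 \RR=\oC[\h^2]/I.
\end{gather*}
This is a two-variable version of the presentation of the coinvariant algebra
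by logarithmic vector fields used in~\cite{AHMMS}. The algebra $\RR$ is
graded and finite-dimensional, and $W\times GL(2)$ acts on it. Let
$\bar\eps^\lambda$ be the standard basis of $\oC[P/\ell P]$. We define
operators on $\oC[P/\ell P]\otimes\RR$ by
\begin{equation}\label{ops}
\begin{aligned}
 \mathsf X_\mu(\bar\eps^\lambda f)&=\q^{2(\mu,\lambda)}\bar\eps^\lambda e^{(\mu,x)}f,&
 \gamma(\bar\eps^\lambda f)&=\q^{(\lambda,\lambda)}\bar\eps^\lambda f(x,y+x),\\
 \mathsf Y_\mu(\bar\eps^\lambda f)&=\bar\eps^{\lambda+\mu}e^{(\mu,y)}f,&
 \mathsf F(\bar\eps^\lambda f)&=\ell^{-r/2}\sum_\kappa
   \q^{2(\lambda,\kappa)}\bar\eps^\kappa f(-y,x),
\end{aligned}
\end{equation}
and we set
\[
 \cN=(\oC[P/\ell P]\otimes\RR)^W.
\]
In Sec.~\ref{sec:rep} we construct a finite-dimensional representation
$\repZ$ of $\daha$ with $\ee\repZ=\cN^*$. The operators $C_V$ and $H_V$ act on
$\cN^*$ as the transposes of $\chi_V(\mathsf X)$ and $\chi_V(\mathsf Y)$. The
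transposes $\modS$ of $\mathsf F$ and $\ribbon$ of
$\q^{(\rho,\rho)}\gamma^{-1}$ extend to $\repZ$ and realize $\sigma$ and
$\tau_+^{-1}$.

\subsection{Symmetrization}
Let $\repT=\ee\repZ$. Its multiplication, a pointwise product of functions, is
described in Sec.~\ref{sec:E}. We call a weight \emph{regular} if its class in
$P/\ell P$ has trivial stabilizer in $W$, and use the same word for the
corresponding blocks and eigenvalues.

\begin{Thm}\label{main}
\begin{itemize}
\item $\repT$ is isomorphic to $Z^G$ as a commutative algebra and as a
projective representation of $SL(2,\oZ)$. Every regular block of $Z^G$ has
dimension $(h+1)^r$, and
\[
 \dim Z^G=\frac1{|W|}\prod_{i=1}^r\bigl((h+1)\ell-e_i\bigr).
\]
\item The operator $C_V$ corresponds to multiplication by the Drinfeld image
of~$V$. The Radford images of irreducible characters are joint eigenvectors of
the $C_V$, and their Drinfeld images are joint eigenvectors of the $H_V$. They
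span the joint eigenspaces in $\repT$ with regular eigenvalues.
\item The Gaussian $\ribbon$ corresponds to multiplication by the ribbon
element.
\item For $\g=s\ell(n)$ we have $Z^G=Z$, and $\RR$ is the algebra of diagonal
coinvariants.
\end{itemize}
\end{Thm}

Thus the modular group acts on $Z^G$ through the product of a Weil
representation and an algebraic representation of $SL(2,\oC)$. For $s\ell(2)$
we have $\RR=\oC[x,y]/(x,y)^2$, and we recover Kerler's
decomposition~\cite{Ker}.

In Sec.~\ref{sec:center} we map the dual of $Z^G$ onto $\cN$. In
Sec.~\ref{sec:block} we obtain the upper bound that makes this map bijective,
and Sec.~\ref{sec:proof} completes the proof.

\subsection{Structure of the principal block}
The upper bound comes from a description of the whole principal block $Z_0$ of
$Z$. The isospectral commuting variety is the reduced variety of points
$(a,b,x,y)\in\g^2\times\h^2$ such that $[a,b]=0$ and $F(a,b)=F(x,y)$ for all
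$G$-invariant polynomials $F$. Let $\XX$ be its normalization, and let $\mm$ be
the ideal of the origin in $\oC[\g^2]$.

\begin{Thm}\label{block}
For every $\g$ there is an isomorphism of $G$-modules
\[
 Z_0^*\cong\oC[\XX]/\mm\,\oC[\XX].
\]
\end{Thm}

In Appendix~\ref{app} we prove that the isospectral commuting variety of
$g\ell(n)$ is already normal. This gives the last item of Theorem~\ref{main}.

\subsection{Notation}
We write $\cB=G/B$, $N=\dim\cB$, and $\nn\subset\bb$ for the Lie algebras of
the unipotent radical and of $B$. We regard $B$-modules as vector bundles
on~$\cB$. We put $\delta=\sum_w\sgn(w)X_{w\rho}$. The value of $X_\mu$ at the
point $\q^{2\lambda}e^x$ is $\q^{2(\mu,\lambda)}e^{(\mu,x)}$.

The group $\widehat W=W\ltimes\ell P$ acts on $P$. Since $\ell P\cap Q=\ell Q$,
the stabilizer $W_\lambda$ of a weight lies in $W\ltimes\ell Q$ and is generated
by reflections. Every alcove contains a weight of $\widehat W\rho$. We use the
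following lemma of Jantzen \cite[II.7.7]{Jan}.
\begin{itemize}
\item[(J)] Let $\lambda,\mu$ lie in the closure of one alcove, and let $V$ have
extremal weight $\mu-\lambda$. If $\nu$ is a weight of $V$, then
$\lambda+\nu\in\widehat W\mu$ if and only if $\lambda+\nu\in W_\lambda\mu$. These
weights $\nu$ are extremal.
\end{itemize}

\section{Representation}\label{sec:rep}
In this section we study $\RR$ and $\cN$ and then define $\repZ$.

\subsection{The algebra $\RR$}
Call a family $(g_w)_{w\in W}$ in $\oC[\h^2]$ \emph{admissible} if
$g_w-g_{ws_\alpha}\in I_\alpha$ for all $w$ and $\alpha$.

\begin{lemma}\label{ideal}
The ideal $I$ is spanned by the sums $\sum_w(w^{-1}m)g_w$, where $m$ is a
linear form on $\h^2$ and $(g_w)$ is admissible. It contains all $W$-invariants
without constant term. In particular, $\dim\RR<\infty$ and $\RR^W=\oC$.
\end{lemma}
\begin{proof}
For $m=(\beta,x)$ the sum equals $(x,\phi)$, where
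$\phi=\sum_wg_w\,w^{-1}\beta$. Pairing $w$ with $ws_\alpha$ shows that
$(\alpha,\phi)\in I_\alpha$. Conversely, for $\phi\in\mathsf{Der}$ and
$\beta\ne0$ the family $g_w=(\phi,w^{-1}\beta)$ is admissible, and by Schur's
lemma the sum is a nonzero multiple of $(x,\phi)$. The same holds with $y$ in
place of $x$.

If $f$ is invariant, then $(\alpha,\nabla_xf)$ and $(\alpha,\nabla_yf)$ are odd
under $s_\alpha$, so both gradients lie in $\mathsf{Der}$. Euler's formula gives
the second statement.
\end{proof}

\begin{prop}\label{dim}
As a $W$-module, $\RR\otimes\sgn$ has the character $(h+1)^{\dim\h^w}$. Hence
$\dim\RR=(h+1)^r$ and $\dim\cN=|W|^{-1}\prod_i((h+1)\ell-e_i)$.
\end{prop}
\begin{proof}
Boixeda Alvarez and Losev~\cite{BAL} consider a partial resolution of $\h^2/W$
and a Procesi bundle $\cP$ on its smooth locus, with endomorphism algebra
$\oC[\h^2]\rtimes W$ and sign component $\cO(1)$. They put
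$B_1=\Hom(\cP,\cP\otimes\cO(1))$. Their Theorem~1.2 says that tensoring $B_1$
with the trivial one-dimensional module, over the algebra acting on the target,
gives the permutation representation of $W$ on the coroot lattice modulo $h+1$.
Its character is $(h+1)^{\dim\h^w}$~\cite{Som}. We identify this tensor product
with $\RR\otimes\sgn$.

Over the image of the free locus, $\cP$ is the direct image of $\cO_{\h^2}$.
There multiplication identifies $\cP\otimes\cO(1)$ with $\cP$, twisting the
$W$-action by the sign. So elements of $B_1$ are operators
$\beta=\sum_w\sgn(w)\,w\,g_w$ with $g_w\in\oC[\h^2]$. By normality, it remains to
impose regularity at the generic points of the exceptional divisors. These lie
over the reflection loci, and the transverse model is $\cP=\cO\oplus\cO(1)$ on
$T^*\mathbb P^1$ \cite[\S2.3]{BAL}. In this model the only condition is that
the component $\cO\to\cO(2)$, an even function on $\oC^2$, vanishes at the
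origin. Thus $\beta\in B_1$ if and only if
$\beta\,\oC[\h^2]\subset\bigcap_\alpha I_\alpha$, that is, if and only if $(g_w)$ is
admissible.

Let $\ee_-$ be the sign idempotent of $W$. Then $\ee_-\beta=\ee_-\sum_wg_w$, and
$\ee_-B_1=\ee_-\oC[\h^2]$. The tensor product is the quotient of this space by
the elements $\ee_-m\beta=\ee_-\sum_w(w^{-1}m)g_w$ with $m$ linear. By
Lemma~\ref{ideal} it is $\RR\otimes\sgn$.

The character of $\oC[P/\ell P]$ is $\ell^{\dim\h^w}$~\cite{Som}. The last
statement follows from the identity
$\sum_w\sgn(w)s^{\dim\h^w}=\prod_i(s-e_i)$.
\end{proof}

\subsection{The module $\cE$}\label{sec:E}
Let $S$ be the ring of formal power series in $x\in\h$, and let
$\cE=\bigoplus_{\lambda\in P}S\eps^\lambda$ be the group algebra of $P$ over $S$.
We define $S$-linear operators by
\[
 \mathsf X_\mu\eps^\lambda=\q^{2(\mu,\lambda)}e^{(\mu,x)}\eps^\lambda,\qquad
 \mathsf Y_\mu\eps^\lambda=\eps^{\lambda+\mu},\qquad
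 \gamma\eps^\lambda=\q^{(\lambda,\lambda)}e^{(\lambda,x)}\eps^\lambda.
\]
The $W$-equivariant map
\[
 j:\cE\to\widehat\cE=\oC[P/\ell P]\otimes\oC[[x,y]],\qquad
 f\eps^\lambda\mapsto\bar\eps^\lambda f(x)e^{(\lambda,y)},
\]
intertwines them with the operators~\eqref{ops}. Let $\pi:\widehat\cE\to\cN$ be
averaging over $W$ followed by reduction modulo $I$. We also write $\pi$ for
$\pi j$. The map $\pi:\cE^W\to\cN$ is onto and $x$-adically continuous.

\begin{lemma}\label{gen}
The subspace generated from $\eps^0$ by the operators $\chi_V(\mathsf X)$ and
$\chi_V(\mathsf Y)$ is $x$-adically dense in $\cE^W$. Every endomorphism of $\cN$
commuting with these operators is a scalar.
\end{lemma}
\begin{proof}
The points $\q^{2\lambda}$ and $\q^{2\mu}$ are $W$-conjugate exactly when
$\mu\in\widehat W\lambda$. So symmetric polynomials in $\mathsf X$ approximate the
projection $\pr_\lambda$ onto the span of an orbit $\widehat W\lambda$. For regular
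$\mu$ they also approximate any Taylor series at $\q^{2\mu}$. The operators
$\chi_V(\mathsf Y)$ produce $\sum_w\eps^{w\mu}$ from $\eps^0$. Hence the closure
contains $\sum_ww(f\eps^\mu)$ for all $f\in S$ and regular $\mu$.

Given any $\lambda$, choose $\mu$ inside an alcove whose closure contains
$\lambda$, and let $V$ have extremal weight $\lambda-\mu$. By (J), the operator
$\pr_\lambda\chi_V(\mathsf Y)$ sends $\sum_ww(f\eps^\mu)$ to $\sum_ww(f\eps^\lambda)$.
This proves density.

It follows that $\pi(\eps^0)$ generates $\cN$. This vector spans
$\pr_0\cN=\RR^W$, which proves the second statement.
\end{proof}

The multiplication in $\cN^*$ is defined as follows. A \emph{multiplier} is a
$W$-equivariant operator $\zeta:\eps^\lambda\mapsto\zeta_\lambda\eps^\lambda$, with
$\zeta_\lambda\in S$, that preserves the kernel of $\pi|_{\cE^W}$. It acts on $\cN$
and hence on $\cN^*$. For $f=\sum f_\lambda\eps^\lambda\in\cE^W$ put
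\begin{equation}\label{unit}
 \mathbf 1(\pi f)=\Bigl[\delta(e^x)^{-1}\sum_\lambda
 f_\lambda(x)\,\delta(\q^{2\lambda}e^x)\Bigr]_{x=0}.
\end{equation}
The product is $(\zeta\mathbf 1)(\zeta'\mathbf 1)=\zeta\zeta'\mathbf 1$. We show in
Sec.~\ref{sec:proof} that $\mathbf 1$ and this product are well defined on all
of $\cN^*$.

\subsection{The representation $\repZ$}
Let $A$ be the quantum torus generated by $X_\mu$ and $D_\nu$
($\mu,\nu\in P$), with $D_\nu X_\mu=q^{(\mu,\nu)}X_\mu D_\nu$. It acts on $\cE$ and
on $\oC[P/\ell P]\otimes\RR$ from the right, $X_\mu$ by $\mathsf X_\mu$ and $D_\nu$
by $\mathsf Y_\nu$. Thus $\cN^*$ is a left $A^W$-module. The next proposition is
well known for generic $q$. We give a proof that covers our value of $q$.

\begin{prop}\label{iota}
There is a homomorphism $\iota:\ee\daha\ee\to A^W$ with
$\iota(C_V\ee)=\chi_V(X)$ and $\iota(H_V\ee)=\chi_V(D)$.
\end{prop}
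\begin{proof}
First let $q$ and $t_\alpha$ be independent variables. An element of
$\ee\daha\ee$ acts on symmetric Laurent polynomials as a $W$-invariant
difference operator $L=\sum_\nu c_\nu(X)D_\nu$. Fix $\nu$ and a root $\alpha$, and
put $m=\langle\nu,\alpha^\vee\rangle$. The residue conditions of
Ginzburg, Kapranov and Vasserot~\cite{GKV}, summed over $W$, give the following.
\begin{itemize}
\item[(a)] The poles of $c_\nu$ are simple and lie on divisors
$q_\alpha^nX_\alpha=1$. The sum $c_\nu+c_{\nu+(n-m)\alpha}$ is regular on such a
divisor.
\item[(b)] $c_\nu$ vanishes on $t_\alpha q_\alpha^nX_\alpha=1$ for $0\le n<m$.
\end{itemize}
Now put $t_\alpha=q_\alpha$, keeping $q$ generic, and consider the divisor
$q_\alpha^nX_\alpha=1$ with $n\ge1$. If $m>n$, a zero from (b) cancels the pole
of $c_\nu$. If $m<n$, this argument applies to $c_{\nu+(n-m)\alpha}$, so $c_\nu$ is
regular by (a). If $m=n$, there was no pole by (a), and (b) gives a zero.
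Negative $n$ are treated by changing the sign of $\alpha$. For $n=0$ a pole can
occur only when $m\ne0$.

Therefore $\delta c_\nu/D_\nu(\delta)$ is a Laurent polynomial, that is,
$\delta L\delta^{-1}\in A^W$. We define $\iota$ by $L\mapsto\delta L\delta^{-1}$. The
Macdonald polynomials at $t_\alpha=q_\alpha$ are the Weyl characters, which gives
the formula for $H_V$. By Gauss's lemma the coefficients of
$\delta L\delta^{-1}$ have no pole at our root of unity, so $\iota$ specializes.
\end{proof}

We define $\repZ$ as the quotient of $\daha\ee\otimes_{\ee\daha\ee}\cN^*$ by its
largest submodule annihilated by $\ee$. Then $\repT=\ee\repZ=\cN^*$.

The space $\repZ$ is finite-dimensional. Indeed, $\daha\ee=\oC[X]\,\oC[Y]\,\ee$,
symmetric polynomials in the $X_{\ell\mu}$ are central in $\daha$, and symmetric
polynomials in $Y$ commute with $\ee$. So $\daha\ee$ is a finitely generated
right $\ee\daha\ee$-module.

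\section{$PSL(2,\oZ)$ action in $\repZ$}
The group $SL(2,\oZ)$ acts on $A$ by
\[
 \sigma(X_\mu)=D_\mu,\quad \sigma(D_\mu)=X_{-\mu},\qquad
 \tau_+(X_\mu)=X_\mu,\quad \tau_+(D_\mu)=\q^{-(\mu,\mu)}X_{-\mu}D_\mu .
\]

\subsection{The homomorphism $\iota$}
\begin{prop}\label{equiv}
The homomorphism $\iota$ commutes with $\sigma$ and $\tau_+$.
\end{prop}
\begin{proof}
It suffices to treat generic $q$, where $\iota$ is injective. On both algebras
$\tau_+$ is conjugation by the Gaussian, which commutes with $\delta$.

The maps $\iota\sigma$ and $\sigma\iota$ agree on the subalgebra $A'$ generated
by the $C_V\ee$ and $H_V\ee$. By Galois theory, the symmetric functions of $X$
and of $q^\nu X$ generate the field of rational functions invariant under the
stabilizer of $\nu$ in $W$. Hence every $W$-invariant difference operator with
rational coefficients is a combination, over $\oC(X)^W$, of the operators
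$(\sum_wD_{w\nu})f(X)$ with $f$ a symmetric polynomial. So for each
$L\in\ee\daha\ee$ there is a nonzero symmetric $f(X)$ with $fL\in A'$. Since $A$
is a domain, $\iota\sigma(L)=\sigma\iota(L)$.
\end{proof}

\subsection{The operators $\modS$ and $\ribbon$}
\begin{prop}
The operators $\modS$ and $\ribbon$ extend to $\repZ$ and satisfy
$\modS L\modS^{-1}=\sigma(L)$ and $\ribbon^{-1}L\ribbon=\tau_+(L)$ for $L\in\daha$.
They define projective representations of $B_3$ on $\repZ$ and of $SL(2,\oZ)$
on~$\repT$.
\end{prop}
\begin{proof}
From \eqref{ops} we get
\[
 \mathsf F\mathsf Y_\mu=\mathsf X_\mu\mathsf F,\qquad
 \mathsf F\mathsf X_\mu=\mathsf Y_{-\mu}\mathsf F,\qquad
 \gamma^{-1}\mathsf Y_\mu\gamma=\q^{-(\mu,\mu)}\mathsf Y_\mu\mathsf X_{-\mu},
\]
and $\gamma$ commutes with $\mathsf X_\mu$. Transposing shows that $\modS$ and
$\ribbon^{-1}$ realize $\sigma$ and $\tau_+$ on the $A^W$-module $\cN^*$. By
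Proposition~\ref{equiv} they extend to $\repZ$ by
$L\otimes z\mapsto\sigma(L)\otimes\modS z$ and
$L\otimes z\mapsto\tau_+(L)\otimes\ribbon^{-1}z$. A word in these operators that
acts trivially on $A$ is a scalar on $\cN^*$ by Lemma~\ref{gen}. If it also acts
trivially on $\daha$, it is a scalar on $\repZ$.
\end{proof}

\section{The center and its dual}\label{sec:center}
In this section we construct a surjection from the dual of $Z^G$ onto $\cN$. We
then reduce its injectivity to the principal block.

\subsection{Standard facts}
The algebra $\uu$ is a factorizable ribbon Hopf algebra. We refer to
\cite{LM,FGST,LQ3} for the Drinfeld and Radford maps. The Drinfeld image of a
Weyl module $V$ acts on a module of highest weight $\Lambda$ by
$\chi_V(\q^{2(\Lambda+\rho)})$. This defines a homomorphism $\oC[X]^W\to Z$. Its
generalized eigenspaces are the blocks~\cite{BG}, and we write $\pr_\lambda$ for
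the block idempotent at $\q^{2\lambda}$. The principal block is
$Z_0=\pr_\rho Z$.

On $Z$, let $C_V$ be multiplication by the Drinfeld image of $V$. Let $H_V(z)$
be the partial quantum trace over $V$ of the action of $z$ on $V\otimes-$. The
modular group acts projectively by multiplication by the ribbon element and by
the Fourier transform $\modS_\uu$, which sends Drinfeld images to Radford
images. We have
\begin{equation}\label{SCH}
 \modS_\uu C_V\modS_\uu^{-1}=H_V,\qquad \modS_\uu H_V\modS_\uu^{-1}=C_{V^*}.
\end{equation}
All these operators commute with $G$. Indeed, the transmutation of $\uu$ is a
Hopf algebra in the ribbon category of modules over Lusztig's quantum group.
The operators are built from its structure maps, integral and twist, which are
morphisms in that category.

For $f\in\oC[X]^W$ we have, in $Z$,
\begin{equation}\label{HV}
 H_V(f)=\delta^{-1}\chi_V(D)(\delta f).
\end{equation}
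To see this, take $f=\chi_{V'}$ with $V'$ of highest weight $\Lambda$. The
left side is a loop colored by $V'$ with a meridian colored by $V$. The meridian
acts on $V'$ by $\chi_V(\q^{2(\Lambda+\rho)})$, and the Weyl character formula
gives the same eigenvalue on the right.

Let $HH=\uu/[\uu,\uu]$. It is spanned by the classes $[\Pi,g]$ of
endomorphisms $g$ of projective modules $\Pi$. The modified trace $\mathsf t$
of~\cite{BBG} gives a perfect pairing
$\langle z,[\Pi,g]\rangle=\mathsf t_\Pi(zg)$ between $Z$ and $HH$. We normalize it
by $\mathsf t_{St}(1)=1$ on the Steinberg module, and let $G$ act on $HH$
dually. By the partial trace property, the transpose of $H_V$ is
$[\Pi,g]\mapsto[V\otimes\Pi,1\otimes g]$. The class $[St,1]$ is $G$-invariant,
since its block is one-dimensional.

The zero weight space $HH^{(0)}\supset HH^G$ is spanned by the classes of degree
zero endomorphisms of $P$-graded projective modules. The relations are
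linearity, cyclicity, and invariance under grading shifts by $\ell P$.

\subsection{Traces on Verma modules}
We use the deformed category $\mathcal C_S$ of Andersen, Jantzen and
Soergel~\cite{AJS}, as do the authors of~\cite{BBASV}. Its objects are finitely
generated $P$-graded $S$-modules with an action of the De Concini--Kac algebra.
The $\ell$th powers of the root vectors act by zero, and $K_\mu$ acts in degree
$\lambda$ by $\q^{(\mu,\lambda)}e^{(\mu,x)/2}$. Let $M(\lambda)$ be the baby Verma
module of highest weight $\lambda+(\ell-1)\rho$. We need the following facts
from~\cite{AJS}.
\begin{itemize}
\item Graded projective $\uu$-modules lift to projective objects $\Pi$. For an
$S$-free object $M$, the space $\Hom(\Pi,M)$ is free over $S$ and commutes with
base change. The module $M(0)$ lifts $St$.
\item Over the residue field of the prime $(\alpha,x)$ of $S$, a simple object
occurs either in exactly one $M(\lambda)$, and then
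$\langle\lambda,\alpha^\vee\rangle\in\ell\oZ$, or in exactly two, $M(\lambda)$ and
$M(\lambda')$, with $\lambda'\in s_\alpha\lambda+\ell\oZ\alpha$. The multiplicities are
one.
\end{itemize}
For an endomorphism $g$ of a projective object $\Pi$ of $\mathcal C_S$, put
\[
 \ch(\Pi,g)=\sum_\lambda\operatorname{tr}_S\bigl(g\mid\Hom(\Pi,M(\lambda))\bigr)\,
 \eps^\lambda\in\cE .
\]

\begin{prop}\label{Theta}
The formula $\Theta[\Pi,g]=\pi\ch(\Pi,g)$, with any lifts of $\Pi$ and $g$, defines
a linear map $\Theta:HH^{(0)}\to\cN$. It takes the transposes of $C_V$, of $H_V$
and of multiplication by the ribbon element to $\chi_V(\mathsf X)$,
$\chi_V(\mathsf Y)$ and $\q^{(\rho,\rho)}\gamma^{-1}$. Its restriction to $HH^G$ is
onto.
\end{prop}
\begin{proof}
Put $f=j\ch(\Pi,g)$. We first show that
\begin{equation}\label{cong}
 f-s_\alpha f\in I_\alpha\widehat\cE\qquad\text{for every root }\alpha .
\end{equation}
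Over the residue field of $(\alpha,x)$ the functor $\Hom(\Pi,-)$ is exact. So
$\ch(\Pi,g)$ is a linear combination of the sums
$\sum_\lambda[M(\lambda):L]\,\eps^\lambda$ with $L$ simple. By the second fact above,
each sum is $s_\alpha$-invariant modulo $\eps^{\ell\alpha}-1$. Under $j$,
multiplication by this element becomes multiplication by
$e^{\ell(\alpha,y)}-1\in I_\alpha$. This proves~\eqref{cong}.

The solutions of \eqref{cong} form a $\oC[[x,y]]$-module. For any solution $f$,
the family $(w^{-1}f)_w$ is admissible in each component of $\widehat\cE$. So
Lemma~\ref{ideal} gives $\pi(mf)=0$ for linear forms $m$, and hence for all
power series $m$ without constant term.

A change in the lift of $g$ changes $f$ by a sum of such products. A grading
shift by $\ell\nu$ multiplies $f$ by $e^{\ell(\nu,y)}$. Neither affects $\pi f$.
Linearity and cyclicity are clear, so $\Theta$ is well defined.

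The Drinfeld image of $V$ and the twist, which is the inverse of the ribbon
element, lift to natural endomorphisms of $\mathcal C_S$. The lifts act on
$M(\lambda)$ by $\chi_V(\q^{2\lambda}e^x)$ and, after multiplication by a series
in $1+(x)$, by $\q^{(\lambda,\lambda)-(\rho,\rho)}e^{(\lambda,x)}$. Next,
$V^*\otimes M(\lambda)$ has a filtration by the $M(\lambda-\nu)$, where $\nu$ runs
over the weights of $V$. Hence
$\ch(V\otimes\Pi,1\otimes g)=\chi_V(\mathsf Y)\ch(\Pi,g)$. This gives the three
intertwining relations.

Finally, $\ch(M(0),1)=\eps^0$, and $HH^G$ contains $[St,1]$ and is stable under
the transposes of $C_V$ and $H_V$. Surjectivity follows from Lemma~\ref{gen}.
\end{proof}

\subsection{Translation to the principal block}
The following argument is the usual one for translation functors.

\begin{prop}\label{trans}
For every $\lambda$ there is a Weyl module $V$ such that the $G$-equivariant map
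$\pr_\rho H_V^{\,t}:\pr_\lambda HH\to\pr_\rho HH$ is injective.
\end{prop}
\begin{proof}
Choose $\mu\in\widehat W\rho$ in an alcove whose closure contains $\lambda$, and
let $V$ have extremal weight $\mu-\lambda$. Put $n=|W_\lambda|$. It suffices to
show that the functor $E=\pr_\lambda(V^*\otimes\pr_\mu(V\otimes-))$ on the block of
$\lambda$ is a sum of $n$ copies of the identity.

Let $f\in\oC[X]^W$ act on $\pr_\mu(V\otimes-)$. Composing with coevaluation and
evaluation gives natural maps $i_f:\mathrm{Id}\to E$ and $p_f:E\to\mathrm{Id}$,
with $p_gi_f=H_V(fg\pr_\mu)$. Represent $\pr_\mu$ by a symmetric polynomial that
agrees to high order with $1$ at $\q^{2\mu}$ and with $0$ on the other orbits of
points $\q^{2\kappa}$. By \eqref{HV} and (J), $p_gi_f$ acts on every simple
module of the block by
\[
 \Bigl[\delta(\q^{2\lambda}e^x)^{-1}\sum_{w\in W_\lambda}\sgn(w)\,
 (\delta fg)(\q^{2\mu}e^{w^{-1}x})\Bigr]_{x=0},
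\]
where $w$ acts on $x$ by its linear part.

The denominator is a unit times the product of the positive roots of
$W_\lambda$. Since $\mu$ is regular, $\delta(\q^{2\mu})\ne0$, and the jets of $f$
and $g$ at $\q^{2\mu}$ are arbitrary. Up to a unit, the expression is therefore
the Poincar\'e pairing on the coinvariant algebra of $W_\lambda$, which has rank
$n$. So we can choose $f_1,\dots,f_n$ and $g_1,\dots,g_n$ for which the matrix of
central elements $(p_{g_k}i_{f_l})$ is invertible. Thus $\mathrm{Id}^{\oplus n}$ is
a direct summand of $E$.

By (J), $E$ multiplies the dimension of a baby Verma module by $n$. The
complementary summand is exact and kills the baby Verma modules, so it is zero.
\end{proof}

\section{The principal block}\label{sec:block}
We use two results. The first is due to Bezrukavnikov and
Lachowska~\cite{BL}; for its $G$-equivariance see~\cite{LQ3}. It states that
\begin{equation}\label{BL}
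 Z_0\cong\bigoplus_{i+j+k=0}H^i\bigl(T^*\cB,\ {\textstyle\bigwedge^j}T(T^*\cB)\bigr)^k ,
\end{equation}
where linear functions on the fibers have weight $k=2$.

The second is Ginzburg's DG resolution~\cite{Gin}, valid for any reductive Lie
algebra. Let $\mathcal K=\oC[\bb^2]\otimes\bigwedge\nn^*$ be the Koszul complex of
the commutator map $\bb^2\to\nn$, regarded as a complex on $\cB$. Then
\begin{equation}\label{Gin}
 R\Gamma(\cB,\mathcal K)\cong\oC[\XX],
\end{equation}
concentrated in degree zero. The isomorphism respects the unit, the bigrading
and the actions of $G$ and $\oC[\g^2\times\h^2]$.

\subsection{Proof of Theorem~\ref{block}}
Write $T^*\cB=G\times^B\nn$. The tangent space at $n\in\nn$ is the cokernel of
the injection $\bb\to\g\oplus\nn$, $z\mapsto(z,[n,z])$. Resolve its exterior
powers by Koszul complexes, push forward to $\cB$, and shift the component
$(j,k)$ by $j+k$. Then \eqref{BL} becomes $Z_0=H^0(\cB,\mathcal V)$, where
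\[
 \mathcal V=\Sym\bigl(\bb\oplus\g[-1]\oplus\nn[1]\oplus\nn^*[-2]\bigr).
\]
Here $\Sym$ is the graded symmetric algebra. The differential is the derivation
given on $\bb$ by the above injection, viewed as a map
$\bb\to\g\oplus(\nn^*\otimes\nn)$. Each component $(j,k)$ is a bounded complex of
vector bundles of finite rank.

We apply Serre duality to each component. Since $\omega_\cB=\det\nn$, we have
\[
 \Sym(\nn^*[-1])\otimes\omega_\cB[N]\cong\Sym(\nn[1]),
\]
and this isomorphism turns contraction with an element of $\nn$ into
multiplication by it. Hence $Z_0^*=H^0(\cB,\mathcal Q')$, where
\[
 \mathcal Q'=\Sym\bigl(\bb^*\oplus\g^*[1]\oplus\nn[1]\oplus\nn[2]\bigr)
\]
and the differential is again a derivation. Identify $\nn$ with $(\g/\bb)^*$.
Then $\mathcal Q'$ is freely generated by the coordinates of elements $b\in\bb$,
$\theta'\in\g$, $\bar\theta\in\g/\bb$ and $\bar\xi\in\g/\bb$, of degrees $0$, $-1$,
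$-1$ and $-2$. After changing signs of generators, the differential is
\[
 d\theta'=b,\qquad d\bar\theta=0,\qquad d\bar\xi=-[\bar\theta,b].
\]

Let $\mathcal Q$ be freely generated by the coordinates of $a,b\in\bb$ in
degree~$0$, of $\eta\in\bb$ and $\theta,\theta'\in\g$ in degree $-1$, and of
$\xi\in\g$ in degree $-2$, with
\[
 d\eta=[a,b],\qquad d\theta=a,\qquad d\theta'=b,\qquad d\xi=\eta-[\theta,b].
\]
Taking $\bar\theta$ and $\bar\xi$ to be the classes of $\theta$ and $\xi$ modulo
$\bb$ embeds $\mathcal Q'$ in $\mathcal Q$. Locally on $\cB$, the algebra $\mathcal Q$
is obtained from $\mathcal Q'$ by freely adjoining the remaining coordinates of
$\theta$ and $\xi$ together with their differentials. So the embedding is a
quasi-isomorphism.

Let $\mathcal K'\subset\mathcal Q$ be generated by $a,b,\eta$. The coordinates
$\h^*\subset\bb^*$ of $\eta$ are closed, so $\mathcal K'$ has a filtration with
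associated graded $\mathcal K\otimes\Sym(\h^*[1])$. By \eqref{Gin},
$R\Gamma(\cB,\mathcal K')$ lies in degrees $\le0$ and has $H^0=\oC[\XX]$.

The other generators $\theta,\theta',\xi$ span trivial bundles and have negative
degrees. Filter $\mathcal Q$ by the degree in these generators. This filtration
is finite in each bidegree, where $a,\theta$ have bidegree $(1,0)$, $b,\theta'$
have bidegree $(0,1)$, and $\eta,\xi$ have bidegree $(1,1)$. It shows that
$H^0(\cB,\mathcal Q)$ is the quotient of $\oC[\XX]$ by the ideal generated by the
coordinates of $d\theta=a$ and $d\theta'=b$. This ideal is $\mm\,\oC[\XX]$.
\qed

\smallskip
Following the degrees, we see that the summand $(i,j,k)$ of \eqref{BL} is dual
to the component of bidegree
\begin{equation}\label{bideg}
 \Bigl(N-\frac{i+j}2,\ \frac{j-i}2\Bigr).
\end{equation}

\subsection{The invariant part}
\begin{prop}\label{upper}
The algebra $(\oC[\XX]/\mm\,\oC[\XX])^G$ is a quotient of $\RR$.
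\end{prop}
\begin{proof}
Let $G_0$ be the maximal torus of $G$. The map $G/G_0\times\h^2\to\XX$ is
birational, so $\oC[\XX]^G=\oC[\h^2]$. An element $\phi\in\mathsf{Der}$ defines an
equivariant rational map
\[
 \Phi:\XX\dashrightarrow\g,\qquad (g,x,y)\mapsto\operatorname{Ad}_g\phi(x,y).
\]
It suffices to show that $\Phi$ is regular, because then $(x,\phi)=(a,\Phi)$ and
$(y,\phi)=(b,\Phi)$ lie in $\mm\,\oC[\XX]$.

Let $\Omega\subset\h^2$ be the open set where at most one positive root vanishes
on both $x$ and $y$. For $F\in\oC[\g]^G$ and $c\in\oC$, the element
$\phi=\nabla F(x+cy)$ gives the regular map $\Phi=\nabla F(a+cb)$. We claim that
these elements generate $\mathsf{Der}$ locally on $\Omega$.

At a point where no root vanishes, choose $c$ with $x+cy$ regular; the gradients
then span $\h$. At a point where only $\alpha$ vanishes, choose $c$ so that
$x+cy$ has stabilizer $\{1,s_\alpha\}$. The map $\h/s_\alpha\to\h/W$ is \'etale
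there, so the module generated by the gradients contains the constants in
$\alpha^\perp$. Taking $F$ quadratic gives $x$ and $y$. Together these generate
$\mathsf{Der}$ near the point. Thus $\Phi$ is regular over $\Omega$.

The fibers of $x:\XX\to\h$ have dimension at most $\dim\g$, since in a fiber $a$
lies in finitely many orbits and $b$ centralizes $a$. We have
$\dim\XX=\dim\g+r$, and outside $\Omega$ the point $x$ lies in a subset of
codimension two. So $\Phi$ is regular outside codimension two, and hence
everywhere, as $\XX$ is normal.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{sec:proof}
\subsection{The isomorphism}
The map $\Theta:HH^G\to\cN$ is onto and respects blocks, by
Proposition~\ref{Theta}. For regular $\lambda$ we have $\pr_\lambda\cN\cong\RR$.
Theorem~\ref{block} and Proposition~\ref{upper} give
$\dim\pr_\rho HH^G\le\dim\RR$. Hence $\Theta$ is bijective on the principal
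block.

If $c\in\pr_\lambda HH^G$ and $\Theta c=0$, then $\Theta(\pr_\rho H_V^{\,t}c)=0$ for
all $V$. So $\pr_\rho H_V^{\,t}c=0$, and $c=0$ by Proposition~\ref{trans}. Thus
$\Theta:HH^G\to\cN$ is an isomorphism, and its transpose identifies
$\repT=\cN^*$ with $Z^G$.

The dimensions follow from Proposition~\ref{dim}. The statements on $C_V$ and
$\ribbon$ follow from Proposition~\ref{Theta}. By \eqref{SCH}, the operator
$\modS^{-1}\modS_\uu$ commutes with all $C_V$ and $H_V$, so it is a scalar by
Lemma~\ref{gen}. The two projective actions of $SL(2,\oZ)$ therefore agree.

\subsection{The multiplication}
The subalgebra of $Z^G$ constructed in~\cite{BBASV} consists of specializations
at $x=0$ of elements of the center of $\mathcal C_S$. Its block labelled by
$\lambda$ has the dimension of the $W_\lambda$-sign component of the permutation
representation with character $(h+1)^{\dim\h^w}$ \cite[\S2.2]{HKL}. By
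Proposition~\ref{dim} this is $\dim\RR^{W_\lambda}=\dim\pr_\lambda\cN$. So this
subalgebra is all of $Z^G$, as conjectured in~\cite{BBASV}.

Let $z\in Z^G$, and let a lift of $z$ act on $M(\lambda)$ by $\zeta_\lambda\in S$. Let
$\bar\zeta$ be the $W$-average of the operator
$\zeta:\eps^\lambda\mapsto\zeta_\lambda\eps^\lambda$. An element $f$ of the dense
subspace in Lemma~\ref{gen} is a combination of elements $\ch(\Pi,g)$ whose class
lies in $HH^G$. Therefore
\[
 z\cdot\pi f=\pi(\zeta f)=\pi(\bar\zeta f).
\]
By continuity $z\cdot\pi f=\pi(\bar\zeta f)$ for all $f\in\cE^W$. So $z$ acts on
$\repT$ as a multiplier. Conversely, multipliers commute with each other, and
hence with the regular action of $Z^G$ on $\repT$. So every multiplier acts as
an element of $Z^G$.

It remains to identify the unit. Let $L\in A^W$ be a word in the $\chi_V(X)$ and
$\chi_V(D)$, and put $f=\eps^0\cdot L$. By \eqref{HV}, the pairing of $1\in Z$ with
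$\pi f$ is the value of $\delta^{-1}L(\delta)$ at $X=1$. Since
$(L\delta)(e^x)=\sum_\lambda f_\lambda(x)\delta(\q^{2\lambda}e^x)$, this value
is~\eqref{unit}. By density the unit is $\mathbf 1$. Thus the product of
Sec.~\ref{sec:E} is well defined and is the product of $Z^G$.

\subsection{Eigenvectors}
Simple $\uu$-modules extend to Lusztig's quantum group, so the Radford images of
their characters lie in $Z^G$. These images are linearly independent, and $Z$
acts on each of them by scalars. A regular block contains $|W|$ of them.

The joint eigenspace of the $C_V$ in a regular block of $\repT$ is dual to
$\RR/(x)$. By Lemma~\ref{ideal} this is a quotient of the coinvariant algebra of
$W$, so its dimension is at most $|W|$. Hence the Radford images span it.
Applying $\modS_\uu^{-1}$ gives the statement on Drinfeld images.

\subsection{The case of $s\ell(n)$}
By Theorem~\ref{normal} below, $\oC[\XX]/\mm\,\oC[\XX]$ is a quotient of
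$\oC[\h^2]$. So $G$ acts trivially on $Z_0$ by Theorem~\ref{block}, and on every
block by Proposition~\ref{trans}.

By Lemma~\ref{ideal}, $\RR$ is a quotient of the algebra of diagonal
coinvariants. Both have dimension $(n+1)^{n-1}$, by Proposition~\ref{dim} and
Haiman's theorem~\cite{Hai2}, so they coincide. Together with \eqref{bideg},
this proves the bigraded conjecture of~\cite{LQ1}.
\qed

\section{Discussion}
By Theorem~\ref{block}, Proposition~\ref{trans} and Nakayama's lemma, $Z=Z^G$ if
and only if the isospectral commuting variety is normal. Normality fails for
$sp(6)$, by an example of Haiman recalled in~\cite{Gin}. Outside type $A$,
Theorem~\ref{block} determines the whole principal block as a $G$-module, but we
have constructed the DAHA action only on the invariant part. We expect $Z^*$ to
be given by the formula for $\cN$ with $\oC[\XX]/\mm\,\oC[\XX]$ in place of $\RR$.
The relation between quantum Harish-Chandra bimodules and the affine Hecke
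category~\cite{Vu} may be useful here.

Our root of unity has odd order, as \eqref{BL} requires, whereas \cite{MT}
treats $s\ell(2)$ at even order. In rank one, Theorem~\ref{main} is therefore
the odd order counterpart of their theorem. We have not treated even orders. We
have also defined the multiplication only on $\repT$, while in~\cite{MT} it is
defined on the whole representation.

\appendix
\section{Normality of the isospectral commuting variety}\label{app}
Let $M_n=\oC[\XX]$ for the Lie algebra $\g_n=g\ell(n)$, with Cartan subalgebra
$\h_n$.

\begin{Thm}\label{normal}
The map $\oC[\g_n^2\times\h_n^2]\to M_n$ is onto. Thus the isospectral commuting
varieties of $g\ell(n)$ and $s\ell(n)$ are normal.
\end{Thm}

Normality of the ordinary commuting scheme is the subject of~\cite{SY}, which we
do not use. We use \eqref{Gin} and two theorems of Haiman on the Hilbert scheme
$\Hilb_m$ of $m$ points in the plane.
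\begin{itemize}
\item The isospectral Hilbert scheme $\mathcal X_m\subset\Hilb_m\times\h_m^2$ is
normal and Cohen--Macaulay~\cite{Hai1}. Its structure sheaf gives a vector
bundle $\cP_m$ on $\Hilb_m$.
\item The functor $R\Gamma(\cP_m\otimes-)$ is an equivalence from the derived
category of quasicoherent sheaves on $\Hilb_m$ to that of
$\oC[\h_m^2]\rtimes S_m$-modules. This is the Bridgeland--King--Reid equivalence;
see~\cite{Hai2}.
\end{itemize}

Suppose that the theorem fails for some $n\ge2$. By the graded Nakayama lemma,
there is a nonzero functional $\kappa:M_n\to\oC$ that kills $1$ and the product of
$M_n$ with the augmentation ideal of $\oC[\g_n^2\times\h_n^2]$. Put $d=\binom n2$
and $m=n+d$.

\subsection{Parabolic induction}
Let $\mathsf P\subset GL(m)$ be the stabilizer of $\oC^n$. Let $\mathfrak p$ be its
Lie algebra, with Levi quotient $\mathfrak l=\g_n\oplus\g_d$ and nilradical
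$\mathfrak r$. On the scheme
\[
 \mathfrak P=\{(a,b)\in\mathfrak p^2:\ [a,b]\in\mathfrak r\}
\]
let $\mathcal L$ be the tensor product of the pullback of $M_n\otimes M_d$ with the
Koszul complex of the section $[a,b]$ of $\mathfrak r$. We claim that
\begin{equation}\label{ind}
 R\Gamma(GL(m)/\mathsf P,\mathcal L)\cong M_m ,
\end{equation}
compatibly with the units and with the actions of $GL(m)$ and
$\oC[\g_m^2\times\h_m^2]$.

For a Lie algebra $\mathfrak a$, let
$\mathcal A_{\mathfrak a}=\oC[\mathfrak a^2]\otimes\bigwedge\mathfrak a^*$ be the Koszul
complex of its commutator. The complex $\mathcal K$ for $\g_m$ is obtained from the
complex $\mathcal K$ for $\mathfrak l$ by the semifree extension
$\mathcal A_{\mathfrak l}\to\mathcal A_{\mathfrak p}$. Push it forward along
$\mathsf P/B$ and apply \eqref{Gin} to $\mathfrak l$. The result is
$(M_n\otimes M_d)\otimes_{\mathcal A_{\mathfrak l}}\mathcal A_{\mathfrak p}=\mathcal L$.
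Applying \eqref{Gin} to $\g_m$ gives~\eqref{ind}.

\subsection{Adding a cyclic vector}
Let $\mathcal H$ be the variety of triples $(a,b,v)\in\g_m^2\times\oC^m$ with $v$
cyclic, modulo $GL(m)$. Here $a$ and $b$ need not commute. It contains $\Hilb_m$
as a closed subscheme, and the determinant $\cO(1)$ of the tautological bundle is
ample on $\Hilb_m$. Let $\mathcal Y$ be the scheme of cyclic triples with
$(a,b)\in\mathfrak P$, modulo $\mathsf P$. There is a projective map
$\varrho:\mathcal Y\to\mathcal H$, and passing to $\oC^m/\oC^n$ gives a map
$\varpi:\mathcal Y\to\Hilb_d$. Together they embed $\mathcal Y$ as a closed subscheme
of $\mathcal H\times\Hilb_d$.

Since isospectral Hilbert schemes are normal, on the cyclic loci $M_m$ descends
to $\cO_{\mathcal X_m}$ and $M_d$ descends to $\cP_d$. So $\mathcal L$ descends to
$\mathcal L'\otimes\varpi^*\cP_d$, where $\mathcal L'$ is the pullback of $M_n$
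tensored with the Koszul complex. Formula \eqref{ind} becomes
\begin{equation}\label{push}
 R\varrho_*(\mathcal L'\otimes\varpi^*\cP_d)=\cO_{\mathcal X_m}.
\end{equation}

Let $J$ be the ideal of the origin in the plane. The ideals $J^n\subset J^{n-1}$
have colengths $m$ and $d$, so they define a point $o\in\mathcal Y$. At this point
$a$ and $b$ commute and act by zero on $\oC^n=J^{n-1}/J^n$. Hence $\kappa$ defines
a map of complexes $k:\mathcal L'\to\cO_o$ that is onto on the cohomology sheaf of
degree zero.

By \eqref{push}, the map $R\varrho_*(k\otimes\varpi^*\cP_d)$ is a map of sheaves on
$\mathcal H\times\h_m^2$ with source $\cO_{\mathcal X_m}$. This sheaf is generated by
$1$, and $\kappa(1)=0$. Therefore
\begin{equation}\label{zero}
 R\varrho_*(k\otimes\varpi^*\cP_d)=0 .
\end{equation}

\subsection{The contradiction}
Put $\mathcal F_p=R\varpi_*(\mathcal L'\otimes\varrho^*\cO(p))$. The cohomology sheaves
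of $\mathcal L'$ are coherent and supported on $\Hilb_m\times\Hilb_d$, and $\Hilb_m$
is projective over an affine scheme. By Serre vanishing, for large $p$ the map
\[
 k_p:\mathcal F_p\to\cO_{\varpi(o)}
\]
induced by $k$ is onto on the cohomology sheaf of degree zero. So $k_p\ne0$.

Apply the equivalence $R\Gamma(\cP_d\otimes-)$. By \eqref{push} and the
projection formula, the source of $k_p$ becomes $R\Gamma(\mathcal X_m,\cO(p))$,
which lies in degree zero for large $p$. The target becomes a fiber of $\cP_d$,
also in degree zero. A nonzero morphism between two such objects is nonzero
on~$H^0$. But the map on $H^0$ is obtained from \eqref{zero} by twisting with
$\cO(p)$ and taking sections, so it vanishes. This contradiction proves
Theorem~\ref{normal} for $g\ell(n)$. The variety for $g\ell(n)$ is the product
of the one for $s\ell(n)$ with $\oC^2$, which gives the remaining case.
\qed

\end{document}
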